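\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{defin}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{nt}{Remark}
\newtheorem{Th}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}

\newcommand{\proof}{\noindent{\bf Proof.\ }}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\hh}{\hat{h}}

\begin{document}

\title{Counting polynomials and subvarieties of tori\\ of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count integer polynomials in any number $m$ of variables which have degree at most $n$ and bounded Mahler measure. The logarithm of their number is $n^{m/(m+1)}$, up to a power of $\log n$. The same exponent is obtained for effective cycles of bounded normalized height and of any dimension less than $m$ in an $m$-dimensional torus; in codimension at least two the torsion cycles give the main term.
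\end{abstract}

\section{Introduction}

Only finitely many integer polynomials have bounded degree and bounded Mahler measure. We study their number when the measure stays bounded and the degree grows. The paper has two aims.

The first aim is to find the rate of growth in any number of variables. Let $N_m(n,T)$ be the number of non-zero polynomials in $\Z[x_1,\ldots,x_m]$ of degree at most $n$ in each variable and of Mahler measure at most $T$. We prove that for every fixed $T\ge 1$
$$
n^{\frac{m}{m+1}} \;\ll\; \log N_m(n,T) \;\ll_T\; n^{\frac{m}{m+1}}(\log n)^{5/2}
$$
(see theorem~\ref{main} in section~\ref{count}). The lower bound comes from products of binomials. Thus a polynomial of bounded measure can be specified by $o(n)$ bits, however large $m$ is, although it has $(n+1)^m$ coefficients. The theorem allows different degrees in different variables, and it is uniform in $T$. The uniformity shows that for $m\ge3$ most polytopes in a natural family force the Mahler measure to be at least a power of $n$ (see example~\ref{newton}).

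The earlier work on this problem concerns one variable; it is surveyed in~\cite[\S 11]{Sm}. Boyd and Montgomery~\cite{BM} found an asymptotic formula for the number of products of cyclotomic polynomials, whose logarithm has order $\sqrt n$. Dubickas and Konyagin~\cite{DK} proved the upper bound $T^{n(1+16\log\log n/\log n)}$ for $T\ge 1.3247\ldots$ and large $n$. These results leave $\log N_1(n,T)$ between $\sqrt n$ and $n$. The opposite range, with $n$ fixed and $T$ large, was settled by Chern and Vaaler~\cite{CV}, and a related count inside cyclotomic fields is considered in~\cite{HY}. For $m\ge 2$ we know of no published estimate of the form $\log N_m(n,T)=o(n^m)$.

The second aim is to count subvarieties of the split torus of dimension $m$ over $\Q$. For hypersurfaces the normalized height is the logarithm of the Mahler measure, so this extends the first problem. We show that for each dimension $d<m$ there are $\exp(n^{m/(m+1)+o(1)})$ effective $d$-cycles of degree at most $n$ and bounded normalized height. For $d\le m-2$ the answer is more precise: the logarithm of this number has exact order $n^{m/(m+1)}$, and it is asymptotically equal to the logarithm of the number of torsion cycles (see theorems~\ref{irr} and~\ref{cyc} in section~\ref{subv}).

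The proof has two independent parts. If $\log|P|$ is known approximately in $L^2$, then the coefficients of $P$ can be predicted one after another with few errors (sections~\ref{one} and~\ref{restr}). On the other hand, the discriminants of a square-free $P$ force $\log|P|$ to be close to a short Fourier sum (section~\ref{fourier}).\footnote{Several ingredients have a history. The expression of an integer power series through bounded analytic functions is classical in the theory of Pisot and Salem numbers; see~\cite{Ca} and the account in~\cite{Sm}. Bounding the total error of a predictor by the norm of a hidden vector is a standard device of online learning~\cite{CBL}. The use of the discriminant to control the distribution of roots follows Mignotte~\cite{Mi}, Bilu~\cite{Bi}, and Favre and Rivera-Letelier~\cite{FRL}. The passage to one variable is that of Boyd~\cite{Bo} and Lawton~\cite{La}.}

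Two things are left open. We do not remove the factor $(\log n)^{5/2}$ in the case of hypersurfaces, and we do not claim that our bound for irreducible varieties is sharp.

\section{Notation and conventions}

The integer $m\ge1$ is fixed. Constants implied by $\ll$, $\gg$, $\asymp$ depend only on $m$, unless a subscript shows otherwise.

We write $\T=\{z\in\C:|z|=1\}$, and we integrate over $\T^m$ with respect to the Haar measure of mass $1$. For $f\in L^2(\T^m)$ we denote by $\|f\|$ its norm and by $\hat f(k)$, $k\in\Z^m$, its Fourier coefficients. The distance between $f$ and $t$ modulo constants is
$$
\rho(f,t)=\Bigl(\sum_{k\ne0}|\hat f(k)-\hat t(k)|^2\Bigr)^{1/2}=\min_{a\in\C}\|f-t-a\| .
$$

For a non-zero polynomial $P$ in $m$ variables we put
$$
g_P=\log|P| \ \text{ on } \T^m, \qquad M(P)=\exp\int_{\T^m}g_P .
$$
The measure $M$ is multiplicative, and $M(P)\ge1$ if $P$ has integer coefficients. If $P$ has degree $n_i$ in $x_i$, then its coefficients are at most $2^{n_1+\dots+n_m}M(P)$ in absolute value~\cite{Ma}. Hence all the sets of polynomials which we count are finite. In one variable $M(a\prod(z-\alpha))=|a|\prod\max(1,|\alpha|)$.

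The support of a polynomial is the set of exponents of its non-zero terms. A polynomial is square-free if it is not divisible by the square of a non-constant polynomial. For a power series $F$ in $z$ we write $[F]_\nu$ for the coefficient of $z^\nu$, and we put $\partial=z\,d/dz$.

\section{Polynomials in one variable}\label{one}

\subsection{Basic spaces}

Let $\mathcal H$ be the Hilbert space of power series $U\in\C[[z]]$, and let $\mathcal D$ be the Hilbert space of power series $V\in z\C[[z]]$, for which respectively
$$
\|U\|^2=\sum_{\nu\ge0}|[U]_\nu|^2<\infty, \qquad
\|V\|_*^2=\sum_{\nu\ge1}\frac{|[V]_\nu|^2}{\nu^2}<\infty .
$$
The elements of both spaces are holomorphic functions in the unit disc.

\begin{lemma}\label{spaces}
Let $U\in\mathcal H$ and $V\in\mathcal D$.
\begin{enumerate}
\item $|[UV]_\nu|\le \nu\,\|U\|\,\|V\|_*$ for every $\nu\ge1$.
\item $\partial U\in\mathcal D$ and $\|\partial U\|_*\le\|U\|$.
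\item If $|U|\le\tau$ in the unit disc, then $UV\in\mathcal D$ and $\|UV\|_*\le\tau\|V\|_*$.
\end{enumerate}
\end{lemma}

\proof The first statement follows from the Cauchy--Schwarz inequality, because $\sum_{j\le\nu}|[V]_j|^2\le\nu^2\|V\|_*^2$. The second is clear. Since $4\int_0^\infty se^{-2\nu s}\,ds=\nu^{-2}$, we have
$$
\|V\|_*^2=4\int_0^\infty s\Bigl(\int_\T|V(e^{-s}z)|^2\Bigr)ds
$$
for every holomorphic $V$ with $V(0)=0$. This gives the third statement and proves the lemma.

\subsection{Fractions of small norm}

In this subsection and the next we fix a real trigonometric polynomial $t$ on $\T$ and a number $S\ge0$. We put
$$
\lambda=1+\sqrt2\,S, \qquad G_t=2\sum_{\nu\ge1}\hat t(\nu)z^\nu ,
$$
and we give $\mathcal H\oplus\mathcal D$ the Hilbert norm
$$
\|(U,V)\|^2=\|U\|^2+\lambda^{-2}\|V\|_*^2 .
$$
To a polynomial $Q\in\C[z]$ with $Q(0)\ne0$ we attach the power series
$$
A_Q=\frac{\partial Q}{Q}-\partial G_t \;\in\; z\C[[z]] .
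$$

\begin{defin}
For $\nu\ge0$ let $\Theta_\nu(Q)$ be the set of pairs $(U,V)\in\mathcal H\oplus\mathcal D$ such that
$$
U(0)=1, \qquad U A_Q\equiv V \pmod{z^{\nu+1}} .
$$
Let $\theta_\nu(Q)$ be the element of least norm in $\Theta_\nu(Q)$.
\end{defin}

The set $\Theta_\nu(Q)$ is a closed affine subspace. It is not empty, since we may take $U=1$ and a truncation of $A_Q$ for $V$. So $\theta_\nu(Q)$ exists and is unique. Note that $\Theta_\nu(Q)\subset\Theta_{\nu-1}(Q)$, and that $\Theta_\nu(Q)$ and $\theta_\nu(Q)$ depend only on $[Q]_0,\ldots,[Q]_\nu$.

\begin{prop}\label{small}
Let $q=Q(0)\ne0$ and $\tau=M(Q)/|q|$. If $\rho(g_Q,t)\le S$, then
$$
\|\theta_\nu(Q)\|^2\le2\tau^2 \qquad\text{for all } \nu\ge0 .
$$
\end{prop}

\proof We write $Q=q\prod(1-z/\alpha)$, where $\alpha$ runs over the roots with multiplicities, and we put
$$
U=\prod_{|\alpha|<1}\frac{1-z/\alpha}{1-\bar\alpha z}, \qquad
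G=\sum_{|\alpha|<1}\log(1-\bar\alpha z)+\sum_{|\alpha|\ge1}\log(1-z/\alpha) .
$$
Then $Q=qUe^G$, $U(0)=1$, $G(0)=0$ and $G\in\mathcal H$. The function $U$ is holomorphic on the closed disc, and on $\T$ its modulus equals $\prod_{|\alpha|<1}|\alpha|^{-1}=\tau$. Hence $\|U\|=\tau$, and $|U|\le\tau$ in the disc.

On $\T$ we have $g_Q=\log M(Q)+{\rm Re}\,G$, so $[G]_\nu=2\hat g_Q(\nu)$ for $\nu\ge1$. As $g_Q$ and $t$ are real, we get $\|G-G_t\|^2=2\rho(g_Q,t)^2\le2S^2$.

Now $A_Q=\partial U/U+\partial(G-G_t)$. Therefore the series
$$
V=UA_Q=\partial U+U\,\partial(G-G_t)
$$
satisfies $\|V\|_*\le\tau+\tau\sqrt2\,S=\tau\lambda$ by lemma~\ref{spaces}. The pair $(U,V)$ lies in every $\Theta_\nu(Q)$, and its squared norm is at most $2\tau^2$. This proves the proposition.

\subsection{Prediction of coefficients}

\begin{prop}\label{predict}
There are functions $\pi_\nu:\C^*\times\C^{\nu-1}\to\C$, $\nu\ge1$, which depend only on $t$ and $S$ and have the following property. If $Q\in\C[z]$, $q=Q(0)\ne0$ and $\rho(g_Q,t)\le S$, then
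\begin{equation}\label{errors}
\sum_{\nu\ge1}\bigl|[Q]_\nu-\pi_\nu([Q]_0,\ldots,[Q]_{\nu-1})\bigr|^2
\;\le\; 12(1+S^2)\frac{M(Q)^4}{|q|^2} .
\end{equation}
\end{prop}

\proof We write $\theta_\nu=\theta_\nu(Q)$. Let $\nu\ge1$, $\theta_{\nu-1}=(U,V)$ and $\theta_\nu=(\tilde U,\tilde V)$. The power series $V/U$ agrees with $A_Q$ modulo $z^\nu$. We put
$$
\delta_\nu=[A_Q-V/U]_\nu .
$$
The number $[V/U]_\nu$ depends only on $[Q]_0,\ldots,[Q]_{\nu-1}$. Comparing the coefficients of $z^\nu$ in $Q\cdot(\partial Q/Q)=\partial Q$, we see that the same holds for $[A_Q]_\nu-\nu[Q]_\nu/q$. Hence the formula
\begin{equation}\label{defpi}
\pi_\nu=[Q]_\nu-q\,\delta_\nu/\nu
\end{equation}
defines a function of $[Q]_0,\ldots,[Q]_{\nu-1}$.

Since $\tilde UA_Q\equiv\tilde V \pmod{z^{\nu+1}}$ and $U(0)=\tilde U(0)=1$, we have
$$
U\tilde V-\tilde UV\equiv U\tilde U\,(A_Q-V/U)\equiv\delta_\nu z^\nu \pmod{z^{\nu+1}} .
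$$
The left side equals $U(\tilde V-V)-(\tilde U-U)V$. By lemma~\ref{spaces} and the Cauchy--Schwarz inequality,
\begin{equation}\label{step}
\frac{|\delta_\nu|}{\nu}\le\|U\|\,\|\tilde V-V\|_*+\|\tilde U-U\|\,\|V\|_*
\le\lambda\,\|\theta_{\nu-1}\|\,\|\theta_\nu-\theta_{\nu-1}\| .
\end{equation}

The point $\theta_\nu$ lies in the affine space $\Theta_{\nu-1}(Q)$, whose element of least norm is $\theta_{\nu-1}$. Therefore
$$
\|\theta_\nu-\theta_{\nu-1}\|^2=\|\theta_\nu\|^2-\|\theta_{\nu-1}\|^2 .
$$
By proposition~\ref{small} the sum of these numbers over $\nu\ge1$ is at most $2\tau^2$, where $\tau=M(Q)/|q|$. Using proposition~\ref{small} once more, we obtain from~(\ref{step}) that
$$
\sum_{\nu\ge1}\frac{|\delta_\nu|^2}{\nu^2}\le4\lambda^2\tau^4 .
$$
As $\lambda^2\le3(1+S^2)$, this inequality and~(\ref{defpi}) give~(\ref{errors}). This proves the proposition.

\begin{prop}\label{ball1}
Let $\Sigma\subset\Z_{\ge0}$ be a finite non-empty set, and let $T\ge1$. The number of non-zero $Q\in\Z[z]$ with support in $\Sigma$, $M(Q)\le T$ and $\rho(g_Q,t)\le S$ is at most
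\begin{equation}\label{bound}
2T\,|\Sigma|\,(2|\Sigma|+1)^{48\,T^4(1+S^2)} .
\end{equation}
\end{prop}

\proof Let $qz^a$ be the lowest term of $Q$. We have $a\in\Sigma$ and $1\le|q|\le M(Q)\le T$, so there are at most $2T|\Sigma|$ choices for this term. We fix one of them. Division by $z^a$ does not change $g_Q$. So, after a shift of $\Sigma$, we may assume that $Q(0)=q$.

Let $r_\nu$ be an integer nearest to the real part of $\pi_\nu([Q]_0,\ldots,[Q]_{\nu-1})$, ties being rounded down, and let $e_\nu=[Q]_\nu-r_\nu\in\Z$. If $e_\nu\ne0$, then $|[Q]_\nu-\pi_\nu|\ge|e_\nu|-\frac12\ge\frac12|e_\nu|$. Hence, by proposition~\ref{predict},
$$
\sum_{\nu\ge1}|e_\nu|\le\sum_{\nu\ge1}e_\nu^2\le Y, \qquad\text{where } Y=48\,T^4(1+S^2) .
$$
The numbers $e_\nu$ with $\nu\in\Sigma$, $\nu\ge1$, determine $Q$ by induction on $\nu$. Indeed, $[Q]_\nu=0$ for $\nu\notin\Sigma$, and $[Q]_\nu=r_\nu+e_\nu$ for the other $\nu\ge1$. The vector of these numbers is a sum of $\lfloor Y\rfloor$ vectors, each of which is zero or a coordinate vector up to sign. There are at most $(2|\Sigma|+1)^Y$ such sums. This proves the proposition.

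\begin{nt}{\em
The bound~(\ref{bound}) involves the cardinality of $\Sigma$, but not the size of its elements. This is what allows us to pass to several variables.}
\end{nt}

\section{Polynomials in several variables}

\subsection{Restriction to one-parameter subgroups}\label{restr}

For a function $f$ on $\T^m$ and an integer $L\ge2$ we put
$$
f_L(z)=f(z,z^L,\ldots,z^{L^{m-1}}) .
$$
If $f$ is continuous, then $\int_\T f_L\to\int_{\T^m}f$ as $L\to\infty$, because this is true for characters.

We need the following estimate of Lawton~\cite[Theorem~1]{La}. For each $s\ge2$ there is a constant $C_s$ such that every monic polynomial $Q\in\C[z]$ with exactly $s$ non-zero terms satisfies
\begin{equation}\label{lawton}
{\rm meas}\,\{z\in\T:|Q(z)|\le y\}\le C_s\,y^{1/(s-1)} \qquad (y>0) .
\end{equation}
After division by the leading coefficient, it applies to all integer polynomials with $s$ terms.

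\begin{lemma}\label{limit}
Let $P\in\Z[x_1,\ldots,x_m]$ be non-zero. Then $g_P\in L^2(\T^m)$. For every continuous real function $t$ on $\T^m$ we have, as $L\to\infty$,
$$
M(P_L)\to M(P), \qquad \|g_{P_L}-t_L\|\to\|g_P-t\| .
$$
\end{lemma}

\proof The case of a monomial is clear, so let $P$ have $s\ge2$ terms. For all large $L$ the polynomial $P_L$ also has $s$ terms. For $\varepsilon>0$ the function $g^\varepsilon=\log\max(|P|,\varepsilon)$ is continuous on $\T^m$. By~(\ref{lawton}),
\begin{equation}\label{unif}
\|g_{P_L}-(g^\varepsilon)_L\|^2=\int_0^\infty2u\,{\rm meas}\,\{|P_L|\le\varepsilon e^{-u}\}\,du\ll_s\varepsilon^{1/(s-1)}
\end{equation}
uniformly in $L$. For $\varepsilon'<\varepsilon$ it follows that
$$
\|g^\varepsilon-g^{\varepsilon'}\|^2=\lim_{L\to\infty}\|(g^\varepsilon-g^{\varepsilon'})_L\|^2\ll_s\varepsilon^{1/(s-1)} .
$$
Hence $g_P\in L^2$, and $g^\varepsilon\to g_P$ in $L^2$ as $\varepsilon\to0$. For fixed $\varepsilon$ we have $\int(g^\varepsilon)_L\to\int g^\varepsilon$ and $\|(g^\varepsilon-t)_L\|\to\|g^\varepsilon-t\|$. Together with~(\ref{unif}), this gives both limits and proves the lemma.

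\begin{prop}\label{ballm}
Let $\Sigma\subset\Z_{\ge0}^m$ be a finite non-empty set, let $t$ be a real trigonometric polynomial on $\T^m$, and let $T\ge1$, $S\ge0$. The number of non-zero $P\in\Z[x_1,\ldots,x_m]$ with support in $\Sigma$, $M(P)\le T$ and $\rho(g_P,t)\le S$ is at most~{\rm(\ref{bound})}.
\end{prop}

\proof Let $\varepsilon>0$. The set of these polynomials is finite. For each of them we apply lemma~\ref{limit} to the function $t+a$, where $a=\int(g_P-t)$. We find that for all large $L$ and all $P$ in the set
$$
M(P_L)\le T+\varepsilon, \qquad \rho(g_{P_L},t_L)\le S+\varepsilon .
$$
For large $L$ the map $k\mapsto k_1+k_2L+\dots+k_mL^{m-1}$ is injective on $\Sigma$. So the polynomials $P_L$ are distinct, and their supports lie in one set of cardinality $|\Sigma|$. We apply proposition~\ref{ball1} with the trigonometric polynomial $t_L$, and then we let $\varepsilon\to0$. This proves the proposition.

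\subsection{Fourier coefficients}\label{fourier}

\begin{prop}\label{energy}
Let $P\in\Z[x_1,\ldots,x_m]$ be non-zero, and let $M(P)\le T$. Suppose that the degree of $P$ in $x_i$ is at most $n$, where $n\ge1$ is real.
\begin{enumerate}
\item If $k_i\ne0$, then $|\hat g_P(k)|\le n/2$.
\item If $P$ is square-free and $0<K\le n$, then
$$
\sum_{k\,:\,|k_i|>K}|\hat g_P(k)|^2\le\frac{5n}{K}\log(2nT) .
$$
\end{enumerate}
\end{prop}

\proof We write $y$ for $x_i$ and $x'$ for the other variables. Let $d$ be the degree of $P$ in $y$. If $d=0$, then $\hat g_P(k)=0$ whenever $k_i\ne0$. So let $d\ge1$.

For almost every $x'\in\T^{m-1}$ the polynomial $P_{x'}=P(x',\cdot)$ has $d$ roots $\alpha_1,\ldots,\alpha_d$. We put $\beta_j=\alpha_j$ if $|\alpha_j|\le1$, and $\beta_j=1/\bar\alpha_j$ otherwise. For $y\in\T$ we have
$$
\log|P_{x'}(y)|=\log M(P_{x'})+\sum_j\log|1-\bar\beta_jy| .
$$
Hence, for $\nu\ge1$, the $\nu$-th Fourier coefficient of this function is
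\begin{equation}\label{gnu}
\gamma_\nu(x')=-\frac1{2\nu}\sum_j\bar\beta_j^{\,\nu}, \qquad\text{and so}\qquad |\gamma_\nu(x')|\le\frac d{2\nu} .
\end{equation}
The numbers $\hat g_P(k)$ with $k_i=\nu$ are the Fourier coefficients of $\gamma_\nu$, and $\hat g_P(-k)$ is the complex conjugate of $\hat g_P(k)$. This gives the first statement.

Now let $P$ be square-free. Then its discriminant $\Delta$ with respect to $y$ is a non-zero element of $\Z[x']$, and therefore $\int\log|\Delta|\ge0$. We use two elementary inequalities:
$$
|\alpha_j-\alpha_l|\le\max(1,|\alpha_j|)\max(1,|\alpha_l|)\,|1-\beta_j\bar\beta_l| ,
$$
$$
|1-w|\le r^{-1/2}|1-rw| \qquad (|w|\le1,\ 0<r<1) .
$$
The first is an equality when exactly one of the two roots lies outside the unit disc. In the other cases it reduces to $|\beta_j-\beta_l|\le|1-\beta_j\bar\beta_l|$. The second follows from the identity $|1-rw|^2-r|1-w|^2=(1-r)(1-r|w|^2)$. Thus
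$$
\log|\Delta(x')|\le(2d-2)\log M(P_{x'})+\frac{d^2}2\log\frac1r+\sum_{j\ne l}\log|1-r\beta_j\bar\beta_l| .
$$
Each of the $d$ missing terms with $j=l$ is at least $\log(1-r)$. By~(\ref{gnu}), the sum over all pairs is
$$
\sum_{j,l}\log|1-r\beta_j\bar\beta_l|=-4\sum_{\nu\ge1}r^\nu\nu\,|\gamma_\nu(x')|^2 .
$$
We integrate over $x'$ and obtain
$$
4\sum_{\nu\ge1}r^\nu\nu\,\|\gamma_\nu\|^2\le2d\log T+\frac{d^2}2\log\frac1r+d\log\frac1{1-r} .
$$
Take $J=2d^2$ and $r=1-1/J$. Then $\log(1/r)\le2/J$, and $r^\nu\ge1/4$ for $\nu\le J$. Hence
$$
\sum_{1\le\nu\le J}\nu\,\|\gamma_\nu\|^2\le2d\log T+\frac12+d\log(2d^2)\le2d\log(2dT) .
$$
By~(\ref{gnu}) we also have $\sum_{\nu>J}\|\gamma_\nu\|^2\le d^2/(4J)=1/8$. Consequently
$$
\sum_{|k_i|>K}|\hat g_P(k)|^2=2\sum_{\nu>K}\|\gamma_\nu\|^2\le\frac{4n}K\log(2nT)+\frac14\le\frac{5n}K\log(2nT) .
$$
This proves the proposition.

\section{The number of polynomials}\label{count}

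\subsection{The counting theorem}

Let $\n=(n_1,\ldots,n_m)$ be real numbers with $n_1\ge\dots\ge n_m>0$ and $n_1\ge1$.

\begin{defin}
We denote by $N(\n,T)$ the number of non-zero $P\in\Z[x_1,\ldots,x_m]$ such that $M(P)\le T$ and $\deg_{x_i}P\le n_i$ for all $i$. We denote by $N^{sf}(\n,T)$ the number of square-free polynomials among them. We put
$$
\Phi(\n)=\max_{1\le j\le m}(n_1\cdots n_j)^{1/(j+1)} .
$$
\end{defin}

Clearly $\sqrt{n_1}\le\Phi(\n)\le n_1$, and $\Phi(n,\ldots,n)=n^{m/(m+1)}$. Every exponent $j/(j+1)$ is at least $1/2$, so
\begin{equation}\label{scale}
\Phi(w\n)\le w^{1/2}\,\Phi(\n) \qquad\text{for } 1/n_1\le w\le1 .
\end{equation}

\begin{Th}\label{main}
For all $\n$ as above and all $T\ge1$ we have
$$
\lfloor\Phi(\n)\rfloor\log2\;\le\;\log N(\n,T)\;\ll\;T^4\,\Phi(\n)\,(\log2n_1T)^{5/2} .
$$
\end{Th}

We treat square-free polynomials first. In the two proofs below, $\Phi=\Phi(\n)$ and $\ell=\log2n_1T$.

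\begin{lemma}\label{sf}
We have $\log N^{sf}(\n,T)\ll T^4\,\Phi\,\ell^2$.
\end{lemma}

\proof Let $\Lambda$ be the set of non-zero $k\in\Z^m$ with $|k_i|\le n_i/\Phi$ for all $i$. Since the $n_i$ decrease and $n_1\cdots n_j\le\Phi^{j+1}$, we have
$$
|\Lambda|\le3^m\prod_i\max\Bigl(1,\frac{n_i}\Phi\Bigr)=3^m\max_{0\le j\le m}\frac{n_1\cdots n_j}{\Phi^j}\le3^m\Phi .
$$
Let $P$ be one of the polynomials to be counted. For each $i$ with $n_i\ge1$ we apply proposition~\ref{energy} with $K=n_i/\Phi$. If $n_i<1$, then $P$ does not involve $x_i$. We obtain
$$
\sum_{k\ne0,\ k\notin\Lambda}|\hat g_P(k)|^2\le5m\Phi\ell, \qquad |\hat g_P(k)|\le\frac{n_1}2 \quad (k\ne0) .
$$

Put $D=\lceil3^m\Phi\rceil$. For $k\in\Lambda$ we round the real and imaginary parts of $\hat g_P(k)$ towards zero to multiples of $1/D$. The resulting numbers are the coefficients of a real trigonometric polynomial $t$ with frequencies in $\Lambda$, and
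$$
\rho(g_P,t)^2\le\frac{2|\Lambda|}{D^2}+5m\Phi\ell\le1+5m\Phi\ell .
$$
At most $(n_1D+1)^{2|\Lambda|}$ functions $t$ arise in this way, and the logarithm of this number is $\ll\Phi\ell$.

For each $t$ we apply proposition~\ref{ballm} with $S^2=1+5m\Phi\ell$ and with $\Sigma$ the set of integer points in $\prod[0,n_i]$. Since $|\Sigma|\le(n_1+1)^m$, the logarithm of~(\ref{bound}) is $\ll T^4\Phi\ell^2$. This proves the lemma.

\vspace{0.3cm}
\noindent{\bf Proof of theorem~\ref{main}.} We begin with the upper bound. Write
$$
P=a\prod_{j\in I}P_j^{\,j} ,
$$
where $a\in\Z$, $I$ is a finite set of positive integers, and the $P_j$ are non-constant square-free integer polynomials. Then $|a|\le T$ and $M(P_j)\le T$.

Every $j\in I$ is at most $n_1$, and $\sum_{j\in I}j\le mn_1$. Hence $|I|\le\sqrt{2mn_1}\ll\Phi$. Thus the logarithm of the number of choices for $a$, for $I$, and for the degrees of all the $P_j$ in all the variables is $\ll\Phi\ell$. We fix one choice and put
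$$
w_j=\max_i\frac{\deg_{x_i}P_j}{n_i} .
$$
Then $1/n_1\le w_j\le1$ and $\sum_jjw_j\le m$. The polynomial $P_j$ is among those counted by $N^{sf}(w_j\n,T)$. By lemma~\ref{sf} and~(\ref{scale}), the logarithm of the number of families $(P_j)$ is
$$
\ll T^4\Phi\ell^2\sum_{j\in I}w_j^{1/2}
\le T^4\Phi\ell^2\Bigl(\sum_{j\in I}jw_j\Bigr)^{1/2}\Bigl(\sum_{j\le n_1}\frac1j\Bigr)^{1/2}
\ll T^4\Phi\ell^{5/2} .
$$

For the lower bound we choose $j$ with $n_1\cdots n_j=\Phi^{j+1}$. The number of $k\in\Z^m$ with $0\le k_i\le n_i/\Phi$ for all $i$ is greater than $\prod_{i\le j}(n_i/\Phi)=\Phi$. So there is a set $W$ of $\lfloor\Phi\rfloor$ non-zero vectors of this kind. For every subset $W'\subset W$ the polynomial $\prod_{k\in W'}(1-x^k)$ has measure $1$ and degree at most $n_i$ in $x_i$.

Different subsets give different polynomials. Indeed, after cancellation of common factors we have to compare two disjoint subsets. Let $k$ have the least sum of coordinates in their union. Then $x^k$ has coefficient $-1$ in one product and $0$ in the other. Hence $N(\n,T)\ge2^{\lfloor\Phi\rfloor}$. This proves the theorem.

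\subsection{Remarks and an example}

\begin{nt}{\em
A power of $T$ has to appear in theorem~\ref{main}. A polynomial with $s\le T^2$ terms, all with coefficients $\pm1$, satisfies $M(P)\le\|P\|\le T$. Therefore $\log N(\n,T)\gg T^2$ as long as $T^2$ does not exceed the number of available monomials.}
\end{nt}

\begin{nt}{\em
By~\cite{LSW}, the number $\log M(P)$ is the entropy of the action of $\Z^m$ on the compact group dual to $\Z[x_1^{\pm1},\ldots,x_m^{\pm1}]/(P)$. So theorem~\ref{main} also counts the relations which are supported in a given box and define an action of bounded entropy.}
\end{nt}

\begin{example}\label{newton}{\em
Let $m\ge3$, and let $n$ be even and large. Consider the ball inscribed in the cube $[0,n]^m$, and let $V$ be the set of vertices of the convex hull of its integer points. B\'ar\'any and Larman~\cite{BL} proved that $|V|\asymp n^{m(m-1)/(m+1)}$. The $2^{|V|}$ subsets of $V$ have distinct convex hulls. Put
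$$
\kappa=\frac{m(m-2)}{4(m+1)}, \qquad T=n^{\kappa-\varepsilon} \quad (0<\varepsilon<\kappa) .
$$
By theorem~\ref{main} we have $\log N_m(n,T)=o(|V|)$. Hence, with at most $2^{o(|V|)}$ exceptions, these convex hulls have the following property: every integer polynomial with this Newton polytope has Mahler measure greater than $n^{\kappa-\varepsilon}$.}
\end{example}

\section{Subvarieties of a torus}\label{subv}

\subsection{Normalized height}

Let $\G^m$ be the split torus of dimension $m$ over $\Q$, embedded in $\mathbb P^m$ by $x\mapsto(1:x)$. By a variety we mean a closed subvariety $X\subset\G^m$ which is defined and irreducible over $\Q$. Its degree is the degree of its closure in $\mathbb P^m$. We call $X$ a torsion variety if its geometric components are translates of subtori by torsion points.

The essential minimum $\mu(X)$ is the infimum of the numbers $u$ such that the algebraic points of Weil height at most $u$ are Zariski dense in $X$. We denote by $\hh(X)$ the normalized height of $X$ in the sense of~\cite{DP}. It is additive over geometric components, and it is not divided by the degree. We use three known facts.

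\begin{itemize}
\item[(i)] (Zhang~\cite{Zh}; see also~\cite{DP}.) If $\dim X=d$, then
$$
\frac{\hh(X)}{(d+1)\deg X}\le\mu(X)\le\frac{\hh(X)}{\deg X} .
$$
In particular, torsion varieties have height $0$.
\item[(ii)] (\cite{DP}.) If $X$ is a hypersurface whose equation $P$ is irreducible in $\Z[x_1,\ldots,x_m]$, then $\hh(X)=\log M(P)$.
\item[(iii)] (Dobrowolski~\cite{Do} for $m=1$; Amoroso and David~\cite{AD} in general.) If $X$ is a hypersurface and is not a torsion variety, then $\hh(X)\gg(\log2\deg X)^{-3}$.
\end{itemize}

From now on $d$ is fixed, $0\le d\le m-1$.

\begin{defin}
For $n\ge1$ and $h\ge0$ let $Z^{irr}(n,h)$ be the number of varieties $X$ of dimension $d$ with $\deg X\le n$ and $\hh(X)\le h$. Let $Z(n,h)$ be the number of effective cycles $\sum a_iX_i$ of dimension $d$, including the zero cycle, such that
$$
\sum a_i\deg X_i\le n, \qquad \sum a_i\hh(X_i)\le h .
$$
\end{defin}

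\subsection{Irreducible varieties}

Let $X$ be a variety of dimension $d$. We choose a set $I$ of $d$ indices such that the coordinates $x_I=(x_i)_{i\in I}$ are algebraically independent on $X$. For $j\notin I$ let $Y_j\subset\G^{d+1}$ be the closure of the projection of $X$ to the coordinates $x_I,x_j$. It is a hypersurface. Its irreducible equation $P_j\in\Z[x_I,x_j]$ involves $x_j$.

\begin{prop}\label{proj}
\begin{enumerate}
\item We have $\deg P_j\le\deg X$ and $\log M(P_j)\le(d+1)\hh(X)$.
\item If $X$ is not a torsion variety, then $\hh(X)\gg(\log2\deg X)^{-3}$.
\end{enumerate}
\end{prop}

\proof The projection $X\to Y_j$ is linear and generically finite. The inverse image of a general line is a linear space of codimension $d$ which meets $X$ in at least $\deg Y_j$ isolated points. By B\'ezout's theorem, $\deg P_j=\deg Y_j\le\deg X$. Forgetting coordinates does not increase the Weil height, so $\mu(Y_j)\le\mu(X)$. By (i) and (ii),
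$$
\log M(P_j)=\hh(Y_j)\le(d+1)\deg Y_j\cdot\mu(Y_j)\le(d+1)\deg X\cdot\mu(X)\le(d+1)\hh(X) .
$$

Suppose that all the $Y_j$ are torsion varieties. Let $X_0$ be a geometric component of $X$. For each $j\notin I$ some monomial $x_I^ax_j^b$ with $b\ne0$ equals a root of unity on $X_0$. These $m-d$ monomials are multiplicatively independent. So $X_0$ lies in an algebraic subgroup of dimension $d$ and is one of its components, that is, $X$ is a torsion variety. Hence, if $X$ is not a torsion variety, then (iii) applies to some $Y_j$, and the second statement follows from the first. This proves the proposition.

\begin{Th}\label{irr}
For all $n\ge1$ and $h\ge0$ we have
$$
\log Z^{irr}(n,h)\ll e^{4(d+1)h}\,n^{\frac{d+1}{d+2}}\,(h+\log2n)^{5/2} .
$$
\end{Th}

\proof There are at most $2^m$ sets $I$. By proposition~\ref{proj}, there are at most $N_{d+1}(n,e^{(d+1)h})$ choices for each of the $m-d$ polynomials $P_j$. The equations $P_j=0$, $j\notin I$, define a finite scheme of degree at most $n^{m-d}$ over the field $\Q(x_I)$. The generic point of $X$ is a point of this scheme. So at most $n^{m-d}$ varieties give the same $I$ and the same $P_j$. It remains to apply theorem~\ref{main} in $d+1$ variables. This proves the theorem.

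\subsection{Effective cycles}

By (i) and proposition~\ref{proj}, the number $Z(n,0)$ counts exactly the cycles whose components are torsion varieties.

\begin{lemma}\label{tors}
Let $F(D)$ be the number of torsion varieties of dimension $d$ and degree at most $D$. Then $F(D)\ll D^m$ for all $D>0$, and $F(D)\gg D^m$ for large $D$.
\end{lemma}

\proof Put $c=m-d$. The geometric components of a torsion variety $X$ are cosets of one subtorus $H$ of dimension $d$. The image of $X$ in $\G^m/H\simeq\G^c$ is the Galois orbit of a torsion point, that is, the set of generators of a cyclic group of some order $q$. Thus torsion varieties correspond bijectively to pairs formed by $H$ and a finite cyclic subgroup of $\G^m/H$, and $\deg X=\varphi(q)\deg H$.

The number of cyclic subgroups of order $q$ in $\G^c$ lies between $q^{c-1}$ and $q^c/\varphi(q)$. We claim that
\begin{equation}\label{phi}
\sum_{\varphi(q)\le Y}\frac{q^c}{\varphi(q)}\ll Y^c \qquad (Y\ge1) .
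\end{equation}
We use the classical estimate $\sum_{q\le u}(q/\varphi(q))^s\ll_su$. Multiply each term of~(\ref{phi}) by $(Y/\varphi(q))^s\ge1$. Then the terms with $u/2<q\le u$ contribute $\ll_su^c(Y/u)^s$. We let $u$ run over the powers of $2$, and we take $s=0$ for $u\le Y$ and $s=c+1$ for $u>Y$. This gives~(\ref{phi}). For $d=0$ the group $H$ is trivial and $c=m$, so both statements of the lemma follow.

Let $d\ge1$. The subtori $H$ correspond to the primitive lattices $\Gamma\subset\Z^m$ of rank $d$ formed by their cocharacters. Write a basis of $\Gamma$ as the columns of a matrix with rows $a_1,\ldots,a_m\in\Z^d$. The degree of $H$ is $d!$ times the volume of the convex hull of $0,a_1,\ldots,a_m$. It is therefore comparable with the largest minor of order $d$ of this matrix, and hence with $\det\Gamma$.

By a theorem of Schmidt~\cite{Sc}, for $1\le d\le m-1$ the number of primitive lattices of rank $d$ in $\Z^m$ with determinant at most $Y$ is asymptotic to a positive constant times $Y^m$. This gives the lower bound. By~(\ref{phi}) and partial summation, in which we use $c<m$, we also get
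$$
F(D)\ll\sum_{\deg H\le D}\Bigl(\frac D{\deg H}\Bigr)^c\ll D^m .
$$
This proves the lemma.

\begin{Th}\label{cyc}
The following statements hold as $n\to\infty$.
\begin{enumerate}
\item For every $d\le m-1$ we have $\log Z(n,0)\asymp n^{m/(m+1)}$.
\item If $d=m-1$ and $h\ge0$ is fixed, then
$$
n^{\frac m{m+1}}\ll\log Z(n,h)\ll_hn^{\frac m{m+1}}(\log n)^{5/2} .
$$
\item If $d\le m-2$, then
$$
\log Z(n,h)=(1+o(1))\log Z(n,0)
$$
uniformly for $0\le h\le(\log n)/(4m^3)$.
\end{enumerate}
\end{Th}

\proof Put $D=n^{1/(m+1)}$. By lemma~\ref{tors} there is a set of torsion varieties of degree at most $D$ whose cardinality is $\gg D^m$ and at most $D^m$. The sum of any subset has degree at most $n$. Hence $\log Z(n,0)\gg D^m$.

In the other direction, let $X$ run over all torsion varieties of dimension $d$. By lemma~\ref{tors}, for every $s>0$
$$
\sum_Xe^{-s\deg X}=\int_0^\infty se^{-su}F(u)\,du\ll s^{-m} .
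$$
Since $Z(n,0)\le e^{sn}\prod_X(1-e^{-s\deg X})^{-1}$, we obtain
$$
\log Z(n,0)\le sn+\sum_{j\ge1}\frac1j\sum_Xe^{-js\deg X}\ll sn+s^{-m} .
$$
The choice $s=1/D$ gives the first statement.

If $d=m-1$, then a cycle is determined by its equation. By (ii), this equation has degree at most $n$ and measure at most $e^h$. So the second statement follows from the first and from theorem~\ref{main}.

Finally, let $d\le m-2$ and $h\le(\log n)/(4m^3)$. We split a cycle into its torsion part and the sum of its other components. By proposition~\ref{proj}, the number of these other components, counted with multiplicities, is $\ll h(\log2n)^3\ll(\log n)^4$. Each of them is among the varieties counted by $Z^{irr}(n,h)$. Theorem~\ref{irr} now gives
$$
0\le\log Z(n,h)-\log Z(n,0)\ll(\log n)^7\,n^{\frac{m-1}m+\frac{m-1}{m^3}} .
$$
The exponent of $n$ is less than $m/(m+1)$, because
$$
\frac{m-1}{m^3}<\frac1{m(m+1)}=\frac m{m+1}-\frac{m-1}m .
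$$
Together with the first statement, this gives the third and proves the theorem.

\begin{thebibliography}{99}

\bibitem{AD} F. Amoroso, S. David, {\em Minoration de la hauteur normalis\'ee des hypersurfaces}, Acta Arith. 92 (2000), 339--366.

\bibitem{BL} I. B\'ar\'any, D. G. Larman, {\em The convex hull of the integer points in a large ball}, Math. Ann. 312 (1998), 167--181.

\bibitem{Bi} Yu. Bilu, {\em Limit distribution of small points on algebraic tori}, Duke Math. J. 89 (1997), 465--476.

\bibitem{Bo} D. W. Boyd, {\em Speculations concerning the range of Mahler's measure}, Canad. Math. Bull. 24 (1981), 453--469.

\bibitem{BM} D. W. Boyd, H. L. Montgomery, {\em Cyclotomic partitions}, in: Number Theory (Banff, 1988), de Gruyter, Berlin, 1990, 7--25.

\bibitem{Ca} D. G. Cantor, {\em Power series with integral coefficients}, Bull. Amer. Math. Soc. 69 (1963), 362--366.

\bibitem{CBL} N. Cesa-Bianchi, G. Lugosi, {\em Prediction, Learning, and Games}, Cambridge University Press, 2006.

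\bibitem{CV} S.-J. Chern, J. D. Vaaler, {\em The distribution of values of Mahler's measure}, J. Reine Angew. Math. 540 (2001), 1--47.

\bibitem{DP} S. David, P. Philippon, {\em Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 28 (1999), 489--543.

\bibitem{Do} E. Dobrowolski, {\em On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979), 391--401.

\bibitem{DK} A. Dubickas, S. V. Konyagin, {\em On the number of polynomials of bounded measure}, Acta Arith. 86 (1998), 325--342.

\bibitem{FRL} C. Favre, J. Rivera-Letelier, {\em \'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. 335 (2006), 311--361.

\bibitem{HY} P. Harris, J. Yin, {\em Counting algebraic integers of bounded height in cyclotomic fields}, arXiv:2606.15374.

\bibitem{La} W. M. Lawton, {\em A problem of Boyd concerning geometric means of polynomials}, J. Number Theory 16 (1983), 356--362.

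\bibitem{LSW} D. Lind, K. Schmidt, T. Ward, {\em Mahler measure and entropy for commuting automorphisms of compact groups}, Invent. Math. 101 (1990), 593--629.

\bibitem{Ma} K. Mahler, {\em On some inequalities for polynomials in several variables}, J. London Math. Soc. 37 (1962), 341--344.

\bibitem{Mi} M. Mignotte, {\em Sur un th\'eor\`eme de M. Langevin}, Acta Arith. 54 (1989), 81--86.

\bibitem{Sc} W. M. Schmidt, {\em Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. 35 (1968), 327--339.

\bibitem{Sm} C. Smyth, {\em The Mahler measure of algebraic numbers: a survey}, in: Number Theory and Polynomials, London Math. Soc. Lecture Note Ser. 352, Cambridge University Press, 2008, 322--349; arXiv:math/0701397.

\bibitem{Zh} S. Zhang, {\em Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995), 187--221.

\end{thebibliography}

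\end{document}
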